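\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{question*}{Question}

\newcommand{\Rz}{\mathbb R}
\newcommand{\Cz}{\mathbb C}
\newcommand{\Kz}{\mathbb K}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fI}{\mathfrak i}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
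\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Quasi-isometry invariance of metabelian quotients]{Quasi-isometry invariance of metabelian quotients,\\ and applications to nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that quasi-isometric simply connected nilpotent Lie groups have isomorphic maximal metabelian quotients. As an application, we settle the quasi-isometric classification conjecture for metabelian nilpotent groups, in every dimension and every step: a simply connected nilpotent Lie group which is quasi-isometric to a metabelian one is isomorphic to it. We deduce that being metabelian is a quasi-isometry invariant among finitely generated torsion-free nilpotent groups.
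\end{abstract}

\maketitle

\section{Introduction}

By Gromov's theorem on polynomial growth, the large scale geometry of a finitely generated group tells us whether it is virtually nilpotent. It is much less clear which nilpotent groups share the same geometry. A finitely generated torsion-free nilpotent group is a cocompact lattice in a simply connected nilpotent Lie group, its real Malcev completion. So the question is: Can two such Lie groups be quasi-isometric without being isomorphic? The classification conjecture says that they cannot (see \cite{Cor}).

Pansu \cite{Pan} proved that the associated Carnot group is a quasi-isometry invariant, which settles the conjecture in step two. Shalom \cite{Sha} added the Betti numbers, and Sauer \cite{Sau} the real cohomology algebra (see \cite{GK,AY} for groups without lattices). These invariants do not suffice, since they are constant on several one-parameter families in dimension seven \cite{GK}. Further examples have been separated by Dehn functions \cite{LPT} and by central extensions \cite{DLT}. The preprint \cite{Das} announces the full conjecture, deducing it from the assertion that integrable measure equivalence determines the Malcev completion. That assertion contradicts the theorem in \cite{DLT} that groups with the same Carnot group are integrably measure equivalent, so we regard the conjecture as open.

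This paper has two aims. The first is to produce a new invariant of arbitrary nilpotent groups. The second is to prove the conjecture in the metabelian case.

To state the results, we need some notation. All Lie groups are simply connected and nilpotent, and their Lie algebras are denoted by the corresponding gothic letters. We write $\fg=\fg^1\supseteq\fg^2\supseteq\dotsb$ for the lower central series, $\fg''=[\fg^2,\fg^2]$, and $\gen S$ for the subalgebra generated by $S$.

\begin{theorem*}[Theorem~\ref{main}]
If $G$ and $H$ are quasi-isometric, then $G/G''\cong H/H''$.
\end{theorem*}

\begin{theorem*}[Corollary~\ref{metab}]
If $G$ is metabelian and $H$ is quasi-isometric to $G$, then $H\cong G$.
\end{theorem*}

There is no hypothesis on the step, the centre or the asymptotic cone, and the groups need not have lattices. We do not prove the conjecture beyond the metabelian case, and the following remains open.

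\begin{question*}
Is $G/[G'',G'']$ also a quasi-isometry invariant?
\end{question*}

Let us explain our methods. As in \cite{Sha,Sau,AY}, we replace a quasi-isometry by the dynamical system of its translates. One would like to average its derivative to get a homomorphism, but averaging does not respect the quadratic term in the Maurer--Cartan equation. We deal with this in two stages.

In \S~\ref{s:models}--\S~\ref{s:I}, we show that the members of a minimal subsystem are very close to homomorphisms modulo an ideal of step at most two. For this we blow down along all filtrations which are compatible with the quasi-isometry, and not only along the lower central series. An invariant foliation in the limit allows us to shrink the filtration, and a heat equation produces such foliations as long as all weights are positive. Invariant foliations are a familiar source of rigidity for maps of Carnot groups \cite{Xie,LX}, and we rely on theorems of Kleiner, M\"uller and Xie \cite{KMX1,KMX2}.

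In \S~\ref{s:II}, we average. The remaining error is quadratic, and it need not be small. Modulo $\fg''$, we absorb its large part by a change of basis, and the ergodic theorem takes care of the rest. The proof ends with the fact that orbits of unipotent groups are closed.

\section{Models and filtrations}
\label{s:models}

\subsection{Preliminaries}

We take limits by working in an ultrapower ${}^*\Rz$ over a free ultrafilter on $\mathbb N$. Let $R>0$ be infinite. A number $x$ is
\begin{itemize}
\item \emph{moderate} if $|x|\le R^n$ for some $n\in\mathbb N$, and \emph{tame} if $|x|\le R^{1/n}$ for all $n$;
\item \emph{small} if $|x|\le R^{-1/n}$ for some $n$, and \emph{negligible} if $|x|\le R^{-n}$ for all $n$.
\end{itemize}
Moderate numbers modulo negligible ones form Robinson's field $\Kz=\Kz_R$. The tame elements form a valuation ring $O$, whose maximal ideal consists of the small elements. Limits and boundedness in $\Kz$ refer to its order, while ``finite'' and ``infinitesimal'' have their usual meaning. All our maps are induced by internal maps. Integrals, and products of moderate length, are computed with internal representatives. By the {\L}ojasiewicz inequality, Lie algebras over $\Kz$ and their ideals have internal representatives.

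We will often use the following principles.
\begin{itemize}
\item[(P1)] Given an $R$-tame $L\ge 3$, there is an infinite $R$-tame $\rho$ such that $L$ is $\rho$-tame: take $\log\rho=\sqrt{\log L\log R}$. All $R$-small numbers are then $\rho$-negligible.
\item[(P2)] Suppose that an internal quantity is small, or tame, throughout a class defined by countably many internal conditions. By saturation it is bounded by $R^{-\gamma}$ for a single real $\gamma>0$, or by $R^{\gamma}$ for a single infinitesimal $\gamma$, respectively.
\item[(P3)] Bounded polynomials over $\Kz$ are constant. Hence a bounded orbit of a unipotent group is a point, and a subgroup of a unipotent group which stays within bounded distance of another subgroup is contained in it. Here subgroups are algebraic.
\end{itemize}
Given a map $f$ between groups, we write $c_f(g,x)=f(x)^{-1}f(xg)$.

\subsection{Models of a quasi-isometry}

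Fix a quasi-isometry $f_0:H\to G$. After smoothing, we may assume that $f_0(e)=e$ and that all derivatives of $f_0^{-1}df_0$ are bounded (see \cite{AY}). The group $H$ acts on such maps by $f\mapsto c_f(\cdot,x)$, and the orbit closure of $f_0$ is compact. We fix a minimal closed invariant subset $\Omega$. Its elements are quasi-isometries with uniform constants.

\begin{definition}
An $R$-model of a real group $G$ is an internal map $f:H\to G$ with $f(e)=e$ which induces a bijection $H(\Kz)/H(O)\to G(\Kz)/G(O)$, whose inverse is induced by an internal map $\bar f$. Here $H$ is any internal nilpotent group whose Lie algebra has an orthonormal basis with finite structure constants. The self-maps of the model are the maps $x\mapsto f(h\bar f(x))$, for moderate $h$.
\end{definition}

The coarse Lipschitz constants of $f$ and $\bar f$ are tame, and we may take both maps continuous. An $R$-model is also an $R^\tau$-model for every real $\tau>0$. We may \emph{change base points}, replacing $f$ by $h\mapsto y^{-1}f(xh)$ with $y\in f(x)G(O)$.

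The \emph{original family} consists of the models given by ${}^*\Omega$, for all $R$ and all base points. A real ideal $\fn\subseteq\fg$ is \emph{matched} if for every model in the family, there is an ideal $\fn'\subseteq\fh$ over $\Kz$ such that $f$ takes $N'$-orbits onto $N$-orbits. The restrictions $N'\to N$ then form the \emph{restricted family} of models of $N$. By a \emph{family}, we mean one which is obtained from the original family by finitely many restrictions. Families are defined by countably many internal conditions, so (P2) applies to them.

\begin{definition}
A real ideal $\fk\subseteq\fg$ is rigid if for every model in the family, there is a homomorphism $\pi:H\to G/K$ over $\Kz$ such that $\pi(x)^{-1}f(x)\in G/K$ is tame for all moderate $x$.
\end{definition}

In this situation $\pi$ maps $\fh(O)$ onto $(\fg/\fk)(O)$, as we see on abelianizations using $\bar f$. So rigid ideals are matched. By (P3), applied in $G/K_1\times G/K_2$, the intersection of two rigid ideals is rigid. Hence there is a least rigid ideal.

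\begin{lemma}
\label{average}
Suppose that a model $f$ takes $N'$-orbits onto $N$-orbits, where $\fn'$ and $\fn$ are ideals over $\Kz$. Let $\Ad$ denote the action on $\fn^{\ab}=\fn/[\fn,\fn]$. Then there is a homomorphism $\pi:H\to\Ad(G)$ such that $\pi(x)^{-1}\Ad(f(x))$ is always tame. In particular, the least rigid ideal $\fk$ of a family satisfies $[\fk,\fn]\subseteq[\fn,\fn]$ for all matched $\fn$.
\end{lemma}

\begin{proof}
For $n\in N'$ and moderate $x$, choose $q(n,x)\in N$ with $f(nx)\in q(n,x)f(x)G(O)$, and view $q$ in $\fn^{\ab}$. By overspill, our tame bounds remain valid for $n$ of length at most $r^2$, for some $r$ exceeding all moderate numbers. Let $\mu$ be a left translate, within this range, of the probability measure on $N'$ with density proportional to $(r-d(e,n))_+$. Since nilpotent groups are uniformly doubling \cite{EGS}, a moderate right translation changes $\mu$ by a negligible amount. Therefore
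\[
\lambda(m)=\int\big(q(nm,e)-q(n,e)\big)\,d\mu(n)
\]
is a homomorphism, that is, a linear map $\fn'^{\ab}\to\fn^{\ab}$. As $q(n,x)-q(n,e)$ is moderate uniformly in $n$, we may replace $e$ by $x$ in this formula. It follows that $\Ad(f(x))^{-1}\lambda\Ad(x)$ is tame.

Let $\xi$ be a unit covector on $\fn^{\ab}$. Pulling back a line, we find for each large $s$ a path of length $Ls$ in $N'$, with $L$ tame, along which $\xi q(\cdot,e)$ increases by $s$. Take $s$ to be a large tame multiple of $r$ and slide $\mu$ along this path. Somewhere, $|\xi\lambda|^{-1}$ must be tame. Hence finitely many such $\lambda$ combine to a map $\Lambda:(\fn'^{\ab})^p\to\fn^{\ab}$ with a tame right inverse.

Unipotent maps have determinant one, so the top exterior power of $\Lambda\Ad(x)$ is tame. By (P3), $\ker\Lambda$ is $H$-invariant. So $\Lambda$ induces a representation $\pi$ of $H$ on $\fn^{\ab}$ for which $\Ad(f(x))^{-1}\pi(x)$ and its inverse are tame. By (P3), $\pi(H)\subseteq\Ad(G)$.
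\end{proof}

\subsection{Filtrations}

A \emph{filtration} $t$ of $\fg$ is a decreasing, left continuous family of subspaces $\fg_{\ge a}$, $a\ge0$, which is eventually zero, with $\fg_{\ge0}=\fg$ and $[\fg_{\ge a},\fg_{\ge b}]\subseteq\fg_{\ge a+b}$. We write $t(Y)=\max\{a:Y\in\fg_{\ge a}\}$, and call $t$ \emph{positive} if $t>0$. Its \emph{boxes} are the subgroups
\[
T_r=\exp\Big(\sum_a r^a\,\fg_{\ge a}(O)\Big),\qquad r=R^\tau.
\]

\begin{definition}
A real filtration is preserved if all self-maps of all models permute the left cosets of $T_R$. It is admissible if for every model, $\fh$ has a filtration over $\Kz$, with boxes $T'_r$, such that $f$ takes left cosets of $T'_r$ onto left cosets of $T_r$ for all $r=R^\tau$.
\end{definition}

Admissible filtrations are preserved, and preserved filtrations restrict to preserved filtrations of matched ideals. We write $w$ for the lower central filtration of the original group $G$, and also for the filtrations it induces on subquotients.

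\begin{lemma}
\label{filt}
For every family, the lower central filtration and its multiples are admissible. The intersection of a decreasing sequence of admissible filtrations is admissible. If $t$ is admissible, then $\fg_{>0}$ is matched.
\end{lemma}

\begin{proof}
A model takes balls of radius $r$ to balls of radius $r$, up to tame factors. In $H$, the ball is $\exp\sum_j r^j\fh(O)^j$, where $\fh(O)^j$ is the lower central series of the Lie ring $\fh(O)$. Up to tame factors it has the same volume as the ball in $G$, and this is a pure power of $r$. Letting $r\to\infty$, we get $\fh(O)^j=\fh^j\cap\fh(O)$, which is the first claim.

For the second, the boxes in $H$ decrease for all $r$, so the filtrations of $\fh$ decrease. On both sides, the box of the intersection is the intersection of the boxes. For the third, take the union of all boxes.
\end{proof}

\section{Filtrations and graded systems}
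\label{s:graded}

\subsection{From filtrations to graded systems}

Let $t$ be positive and admissible. Let $\fa=\gr_t\fg=\bigoplus\fa_a$, with dilations $\delta_r$ and a homogeneous norm $|\cdot|$. Given a model, let $\fa'=\gr\fh$. Using adapted orthonormal bases, set $f_{x,r}=\delta_r^{-1}c_f(\delta_r\,\cdot\,,x)$.

For distances between $R^{1/2}$ and $R^2$, the map $f$ is bi-Lipschitz for the homogeneous norms, with a tame constant $L$. Choose any $\rho$ as in (P1). The rescaled group laws differ from the graded ones by $R$-small amounts. So $f_{e,R}$ induces an $L$-bi-Lipschitz bijection $F:A'(\Kz_\rho)\to A(\Kz_\rho)$. From now on, $\Kz=\Kz_\rho$ when we discuss such maps.

The \emph{graded system} of $t$ is the class of all maps $\Psi=FhF^{-1}$, for all models, all $\rho$ and all $h\in A'(\Kz)$. Write $c=c_\Psi$, and call $D(g,x)=\log(g^{-1}c(g,x))$ the \emph{deviation}. Each $\Psi$ and its inverse satisfy
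\begin{equation}
\label{LS}
|c(g,x)|\le L|g|,\qquad |g^{-1}c(g,x)|\le C_x(1+|g|)^{1-\gamma},
\end{equation}
with $L$ tame, $C_x\in\Kz$ and real $\gamma>0$. The second bound holds because $|y^{-1}hy|$ is sublinear in $y$. We record a consequence:
\begin{equation}
\label{poly}
\text{a component of $D(\cdot,x)$ which is polynomial on a graded subgroup vanishes there.}
\end{equation}
Indeed, the first bound makes it homogeneous, and then the second bound kills it.

A real graded subalgebra $\fn$ is \emph{invariant} if $c(n,x)\in N$ for all $n\in N$, all $x$ and all $\Psi$. The maps $c(\cdot,x)|_N$ then form a system on $N$. If $\fn$ is an ideal, we also get a system on $A/N$. By a \emph{system}, we mean a class of maps obtained from a graded system by these two operations. All systems satisfy \eqref{LS}. The next three lemmas also hold, with the same proofs, for a single pair $\Psi^{\pm1}$ and subalgebras defined over $\Kz$.

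\begin{lemma}
\label{young}
Let $Y\in\fa_a$, and let $\fb$ be a graded subalgebra. If the components of weight at most $a$ of all $\log c(e^{sY},x)$ lie in $\fb$, then $c(e^{sY},x)\in B$.
\end{lemma}

\begin{proof}
Cut the segment into pieces of length $\eps$. The increment along each piece is within Euclidean distance $O(\eps^{1+\gamma})$ of $B$. Multiply the increments and let $\eps\to0$.
\end{proof}

The following is a form of the Mautner phenomenon.

\begin{lemma}
\label{mautner}
A uniformly continuous function on $A(\Kz)$ which is right invariant under a graded subgroup is right invariant under its normal closure. In particular, the ideal generated by an invariant subalgebra is invariant.
\end{lemma}

\begin{proof}
Let $\fp$ be the largest graded subalgebra under which the function is invariant, and divide by the largest ideal in $\fp$. Suppose that $\fp\ne0$, and take $Y\in\fp$ of maximal weight. As $Y$ is not central, there are a homogeneous $X$ and a maximal $j\ge1$ with $W=\ad(Y)^jX\ne0$. Since $e^{sY}e^{s^{-j}X}e^{-sY}\to e^{W/j!}$ as $s\to\infty$, we get $W\in\fp$, a contradiction. For the last claim, apply this to $\Psi$ modulo the normal closure.
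\end{proof}

\begin{lemma}
\label{module}
Let $\fn$ be an invariant ideal. For $Y\in\fn_a$, let $D_0(Y,x)\in\fn^{\ab}$ be the component of weight $a$ of $D(e^Y,x)$.
\begin{enumerate}
\item[(i)] $c(g,x)$ and $g$ act in the same way on $\fn^{\ab}$.
\item[(ii)] For homogeneous $X\in\fa$, we have $[X,D_0(Y,x)]=0$ and $D_0([X,Y],x)=0$ in $\fn^{\ab}$.
\item[(iii)] The smallest real graded subspace of $\fn^{\ab}$ containing all $D(n,x)$, $n\in N$, is $\fa$-stable.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For every $r>0$, the map $\delta_r^{-1}c(\delta_r\,\cdot\,,x)$ is a $\rho$-model. By Lemma~\ref{average}, $\Ad c(\cdot,x)$ differs from a homomorphism by a factor $1+O(r^\gamma)$, because $\Ad(A)$ raises weights. Letting $r\to0$, we see that it is a homomorphism. By \eqref{LS}, it is graded and equal to $\Ad$.

Now let $\lambda$ be a functional of weight $m$ on $\fn^{\ab}$. We have $c(n,x)c(g,xn)=c(g,x)c(g^{-1}ng,xg)$, and $c(g,x)^{-1}c(g,xn)\in N$ has norm $O(|g|)$. With (i), this gives
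\begin{equation}
\label{rect}
\lambda\big(\Ad(g^{-1})c(n,x)\big)=\lambda\big(c(g^{-1}ng,xg)\big)+O(|g|^m).
\end{equation}

(ii) Let $X\in\fa_b$ and $m=a+b$, and take $n=e^Y$, $g=e^{-\eps X}$. By Lemmas~\ref{young} and \ref{mautner}, $\lambda c$ vanishes on the normal closure of $e^{\Kz Y}$ in $N$. Modulo that subgroup, $g^{-1}ng=e^{\eps[X,Y]}n_1$ with $|n_1|^m=O(\eps^{1+\gamma})$. Apply \eqref{rect} at the point $xg^{-1}$ to get
\[
\lambda[X,c(e^Y,x)]=\lim_{\eps\to0}\eps^{-1}\lambda c(e^{\eps[X,Y]},x),
\]
locally uniformly in $x$. The right-hand side is homogeneous of degree one in $Y$. So by \eqref{poly}, both sides equal $\lambda[X,Y]$. This is the first claim, and the second follows by integration.

(iii) Suppose that $\lambda$ kills all $D(n,x)$. By \eqref{rect}, $\lambda(\Ad(g^{-1})D(n,x))=O(|g|^m)$. This is a polynomial in $g$ of weighted degree less than $m$, so it vanishes.
\end{proof}

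\begin{lemma}
\label{compare}
Let $t'$ be a preserved filtration and $q>0$. In every system, the homogeneous elements $Y\in\fa_a$ with $t'(Y)\ge qa$ span an invariant subalgebra. The same holds for $t'(Y)>qa$.
\end{lemma}

\begin{proof}
It suffices to treat the graded system of $t$. Choose a basis adapted to both filtrations. Before rescaling by $\delta_R^{-1}$, such an element lies in the $t'$-box of size $R^{1/q}$. So does the increment of a self-map along it. After rescaling, the coordinates with $t'<qt$ are therefore $R$-small.
\end{proof}

\subsection{From graded systems to filtrations}

\begin{lemma}
\label{back}
Let $\fn$ be invariant for the graded system of $t$. There is a real $\gamma>0$ with the following property. Every model has a graded subalgebra $\fn'\subseteq\gr\fh$ over $\Kz_R$ such that for all moderate $x$ and all $r=R^\tau$, the map $f_{x,r}$ takes the unit ball of $N'$ to within $r^{-\gamma}$ of $N$, and its inverse takes the unit ball of $N$ to within $r^{-\gamma}$ of $N'$. If $\fn$ is an ideal, then so is $\fn'$.
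\end{lemma}

\begin{proof}
First consider a limit map $F$, and put $N'=F^{-1}(N)$. Invariance gives $F(yN')=F(y)N$ for all $y$. So $N'$ is a subgroup, closed under moderate powers. Each of its elements is joined to $e$ by a path in $N'$.

Let $p$ be the logarithm of such a path. Choose a basis $p(s_1),\dotsc,p(s_d)$ of its span with maximal volume, so that $p$ has coordinates in $[-1,1]$. Repeat $p|_{[0,s_i]}$ by translation to get a path $p_i$ with $|p_i(s)-s\,p(s_i)|_\infty\le2$ for all $s$. By Brouwer's theorem, $\sum_ip_i(\sigma_i)$ takes every value in the span. A fixed integer multiple of any sum or bracket of two elements of $\log N'$ lies in $\log N'$ \cite[Chapter~6]{Seg}. So $\log N'$ is a subalgebra over $\Kz_\rho$.

Let $\omega$ be its Pl\"ucker vector. The ball of radius $r$ in $N'$ has measure comparable to $|\delta_r^{-1}\omega|^{-1}$. Counting separated points and comparing with $N$, we see that this is a pure power of $r$, up to bounded factors. So $N'$ is graded. If $N$ is normal, then any two cosets of $N'$ are at bounded distance, and $N'$ is normal by (P3).

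By (P1) and (P2), each pair $(x,r)$ thus has a graded subspace $\fn'(x,r)$ which has all the required properties up to an error $r^{-\gamma}$. If $|x^{-1}x'|\le r$ and $r\le r'\le2r$, then $\fn'(x,r)$ and $\fn'(x',r')$ define the same $N'$ for every $\rho$. So they are $r^{-\gamma}$-close, after decreasing $\gamma$. Summing a geometric series, we find that $\fn'(x,r)$ converges as $r\to\infty$, that the limit does not depend on $x$, and that it is $O(r^{-\gamma})$-close to $\fn'(x,r)$.
\end{proof}

\begin{corollary}
\label{shrink}
Let $\fn$ be an invariant ideal, and choose a basis of $\fg$ adapted to $t$ and $\fn$. For small real $\eta>0$, multiplying the weights outside $\fn$ by $1-\eta$ gives an admissible filtration.
\end{corollary}

\begin{proof}
We get a filtration because $\fn$ is an ideal. Do the same on $\fh$, using $\fn'$. The new box of size $r$ is generated by $T_{r^{1-\eta}}$ and the segments of $T_r$ in the directions of $\fn$. Increments along the former are controlled since $t$ is admissible, and increments along the latter by Lemma~\ref{back}.
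\end{proof}

\section{Carnot systems and blocks}
\label{s:carnot}

A \emph{Carnot system} is a system on a Carnot group, $\fa=V_1\oplus V_2\oplus\dotsb$, whose maps are bi-Lipschitz for the Carnot metric with a finite constant. Its \emph{shadows} are the standard parts of the maps $\delta_r^{-1}c(\delta_r\,\cdot\,,x)$. They are real bi-Lipschitz maps, hence differentiable almost everywhere \cite{Pan}. The \emph{rank} of $Y\in V_1\otimes\Cz$ is the rank of $\ad Y$.

\subsection{Groups of Liouville type}

For $v:A\to\fa$ and $X\in V_1$, let $\cL v(X)$ be the part of $Xv+[X,v]$ in $\fa^2$. The solutions of $\cL v=0$ are the contact vector fields. We say that $A$ has \emph{Liouville type} if all contact fields of polynomial growth are polynomial. If $F$ is Lipschitz and $F(y)=y\exp v(y)$, then
\begin{equation}
\label{contact}
Xv+[X,v]=\frac{\ad v}{1-e^{-\ad v}}\,Xv_1\qquad(X\in V_1),
\end{equation}
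where $v_1$ is the component in $V_1$.

We say that $A$ has \emph{finite type} if $V_1\otimes\Cz$ has no non-zero element of rank at most one. The space of contact fields is then finite-dimensional \cite{DR,OW}. The graded $U(\fa)$-module presented by $\cL$ is dual to the space of polynomial contact fields, so it is finite-dimensional too. Thus for every homogeneous left invariant operator $P$ of large degree, there is a left invariant operator $P'$ with
\begin{equation}
\label{finite}
Pv=P'\cL v.
\end{equation}
In particular, finite type implies Liouville type.

Define the \emph{excess} of a map $F$ as $e(x,r)=r^{-1}\min_\phi\sup_{|y|\le r}|c_F(y,x)_1-\phi(y)_1|$, where $\phi$ runs through the graded endomorphisms of $A$.

\begin{lemma}
\label{double}
Let $A$ have Liouville type, and let $L\ge1$ be real. There is a real $\kappa$ with the following property. Let $F$ be an $(L,\eta)$-quasi-isometric embedding of $B(x,\kappa^2r)$ into $A$ with $\kappa\eta/r<e(x,r)\le1/\kappa$. Then $e(x',r')\ge2e(x,r)$ for some $x'\in B(x,\kappa r)$ and $r'\in[r/\kappa,\kappa r]$.
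\end{lemma}

\begin{proof}
Take counterexamples with $\kappa\to\infty$. Normalize so that $x=F(x)$ is the identity element, $r=1$, and the best $\phi$ is the identity. Let $\eps$ be the excess on the unit ball. The affine approximations on neighbouring balls differ by $O(\eps)$. So $v_1/\eps$ subconverges locally uniformly, to a function of growth $|y|\log|y|$.

Equation \eqref{contact} holds along horizontal lines in integrated form, with error $O(\eta)=o(\eps)$. By induction on the layers, $v/\eps$ subconverges to some $v^\infty$ of polynomial growth. The integrals of $[v/\eps,dv_1]$ tend to zero, since $v_1$ has bounded speed and tends to zero uniformly. So $v^\infty$ is a contact field, hence polynomial. By its growth, $v^\infty_1$ is the first layer part of a graded derivation $E$. Then $\phi=\exp(\eps E)$ gives excess $o(\eps)$, a contradiction.
\end{proof}

\begin{corollary}
\label{translation}
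If a Carnot system has Liouville type and all its shadows are affine, then all its deviations vanish.
\end{corollary}

\begin{proof}
The excess is infinitesimal everywhere. If it were non-zero somewhere, then $O(\log\rho)$ applications of Lemma~\ref{double} would make it non-infinitesimal, at a moderate point and scale. So each map is affine, and \eqref{poly} applies.
\end{proof}

The next proof uses that derivatives cannot oscillate around an extreme value, an idea familiar from differential inclusions \cite{Kir}. It is the only place where minimality of $\Omega$ is needed.

\begin{proposition}
\label{select}
Consider the graded system of $w$ for the original family. If $\fI$ is an invariant ideal and $A=(\gr_wG)/I$ has finite type, then all deviations vanish on $A$.
\end{proposition}

\begin{proof}
By Lemma~\ref{back} and transfer, every $f\in\Omega$ determines a real graded ideal $\fI'\subseteq\gr\fh$. It depends continuously and invariantly on $f$, so it is constant. On every ball of radius $r$, the map $f$ induces an $(L,Cr^{1-\gamma})$-quasi-isometry from $(\gr H)/I'$ to $A$. These two groups are isomorphic by \cite{Pan}, and we identify them. Fix $f$. Let $e(x,r)$ be the excess of the induced map, and $\sigma(x,r)$ the mean over $B(x,r)$ of the horizontal derivative of its first layer.

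Let $\sigma_0$ have maximal Euclidean norm among the limit points of $\sigma(x,r)$ as $r\to\infty$, with $x$ arbitrary. For every real blow-down $F$, the first layer $DF$ of its differential satisfies
\begin{equation}
\label{extreme}
\Lambda:=2\,\sigma_0\cdot(\sigma_0-DF)\ge|DF-\sigma_0|^2\quad\text{almost everywhere.}
\end{equation}
Call a ball \emph{good} if $|\sigma-\sigma_0|<\delta$. For small real $\delta$, all large good balls have excess at most $1/\kappa$, by \eqref{extreme} and the Poincar\'e inequality.

Choose a ball $B(x,R)$, with $R$ infinite, on which $\sigma$ is infinitely close to $\sigma_0$. Consider the balls $B(y,r)$ with $r\le R/100$ and $d(x,y)\le R/4+\sqrt{rR}$. We claim that those of infinite radius are good. If not, let $B(y,r_1)$ be a bad one of maximal radius. By \eqref{extreme}, $r_1/R$ is infinitesimal. Starting from $B(y,r)$, we can apply Lemma~\ref{double} a number of times proportional to $\log\min(r/r_1,R/r)$ without leaving the good balls. So
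\[
e(y,r)\le C\big((r_1/r)^\gamma+(r/R)^\gamma\big)
\]
for some real $\gamma>0$. Summing over dyadic scales gives the same bound for $|\sigma(y,r)-\sigma_0|$, up to an infinitesimal. Let $F$ be the blow-down at $(y,r_1)$, and $E(s)$ the mean of $\Lambda$ over $B(e,s)$. Then $0<E(s)\le Cs^{-\gamma}$ for $s\ge1$.

Choose $s_j\to\infty$ with $E(us_j)\le u^{-\gamma/2}E(s_j)$ for all $u\ge1$, and put $E_j=E(s_j)$. Compose $F$ with an automorphism so that $\sigma_0$ becomes the identity, and rescale by $s_j$. Then translate the target, layer by layer, so that $v$ has mean zero on the unit ball. By \eqref{contact}, \eqref{extreme} and the theorems of Poincar\'e and Rellich, $v/\sqrt{E_j}$ subconverges in $L^2_{\rm loc}$ to a contact field. This field is polynomial, and the derivative of its first layer has decaying means. So it is right invariant. Having mean zero, it vanishes.

Now \eqref{contact} gives $\cL v=o(E_j)$ in $L^1_{\rm loc}$. As $\Lambda$ is a linear combination of the $Xv_1$, \eqref{finite} shows that the measures $\Lambda/E_j$ subconverge to a polynomial. This polynomial is non-negative and non-zero, and its means over large balls tend to zero. This is absurd, and the claim follows.

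So there is a real $r_0$ such that on arbitrarily large regions, all balls of any given radius $r\ge r_0$ are good. By minimality, they are good everywhere. As $\delta$ was arbitrary, all blow-downs of all elements of $\Omega$ are affine. Hence so are all shadows, and Corollary~\ref{translation} applies.
\end{proof}

\subsection{Elements of rank at most one}

A \emph{product quotient} is a quotient of a product of copies of a real or complex Heisenberg group by a subspace of the second layer, such that the factors inject, have distinct centres, and are permuted transitively by the graded automorphisms. We need the following results from \cite[\S~1 and Theorem~1.1]{KMX1} and \cite[\S~1 and Theorem~5.1]{KMX2}.

\begin{theorem}[Kleiner--M\"uller--Xie]
\label{KMX}
Let $F$ be a bi-Lipschitz homeomorphism of a Carnot group $B$. The determinant of its Pansu differential has constant sign almost everywhere. If $B$ is a product of non-abelian indecomposable Carnot groups, or a product quotient, then the differential induces the same permutation of the factors almost everywhere.
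\end{theorem}

For a shadow, this permutation is trivial. Indeed, it does not change when $r$ is doubled, and it is trivial for large $r$ by \eqref{LS}, so internal induction applies.

Call the vectors $s^{-1}c(e^{sy},x)_1$ the \emph{slopes} along $y\in V_1$. By overspill, we may let $(x,s)$ range over an internal set, so that maximal slopes exist.

\begin{lemma}
\label{hull}
Let $\Psi$ belong to a Carnot system, and let $Y\in V_1\otimes\Cz$ have rank at most one. Let $Z\subseteq V_2$ be spanned by the real and imaginary parts of $[Y,\fa]$. Let $U\subseteq V_1(\Kz)$ be the smallest subspace which contains the real and imaginary parts of $Y$ and is closed under slopes of $\Psi^{\pm1}$. Then either $U$ is abelian, or $\gen U$ has step two, $[U,U]=Z$ and $[Y,U]\ne0$.
\end{lemma}

\begin{proof}
We build an orthogonal basis $y_1,y_2,\dotsc$ of $U$, beginning with a real orthonormal basis of the span of the two parts of $Y$. Given $y_1,\dotsc,y_i$, let $y_{i+1}$ be the largest component orthogonal to them of a slope along one of them. Slopes along $y_i$ have size $O(|y_i|)$. So $|y_{i+1}|=O(|y_i|)$, and all slopes along basis vectors have finite coordinates in this basis.

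By Lemma~\ref{young}, the maps $\Psi^{\pm1}$ preserve the cosets of $\exp\gen U$, and have finite Lipschitz constants for the Carnot metric in which the $y_i$ are orthonormal. The standard part of this metric group is a real Carnot group $B$, whose layers have the same dimensions as those of $\gen U$. Slopes are averages of derivatives. So by construction, the complexified first layer of $B$ is spanned by the orbits of $Y$ and $\bar Y$ under the group generated by the differentials of the shadows on $B$.

If $Y$ is central in $B$, then $B$ and $U$ are abelian. Otherwise the first layer is spanned by elements of rank one, so $B$ has step two. Elements of rank one with different image lines commute. Hence $B$, modulo the central part of its first layer, is a product quotient whose factors correspond to these lines up to conjugation. By Theorem~\ref{KMX}, there is only one factor. So $\dim[U,U]\le\dim Z$, while $[Y,U]\ne0$ gives $Z\subseteq[U,U]$.
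\end{proof}

\begin{proposition}
\label{rankone}
A Carnot system which is not of finite type has an invariant subalgebra $\gen S$, with $0\ne S\subseteq V_1$ and $[S,\fa^2]=0$, which is abelian or a real Heisenberg algebra.
\end{proposition}

\begin{proof}
Take $Y\ne0$ of rank at most one, real if possible, and let $U$ and $Z$ be as above. By Lemma~\ref{module}~(ii) for the ideal generated by $U$, the first layer deviations $d$ along $U$ satisfy $[d,V_1]\subseteq[U,U]$. Applying this to central $Y$, we see that the central part of $V_1$ is invariant. So assume that it is zero. If $U$ is abelian for every $\Psi$, then $d=0$, and the real and imaginary parts of $Y$ span a suitable $S$.

Otherwise, write $[Y,\cdot]=\xi(\cdot)z$. The Jacobi identity gives $\xi(a)[z,b]=\xi(b)[z,a]$. Taking $a\in U$ with $\xi(a)\ne0$, we see that $Z$ is central. Let $S_Z=\{x\in V_1:[x,V_1]\subseteq Z\}$. It commutes with $\fa^2$. It contains $U$ for every $\Psi$, so $[S_Z,S_Z]=Z$.

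We claim that $\gen{S_Z}$ is invariant. The differentials of shadows take $Y$ into $S_Z\otimes\Cz$, so they preserve $Z$ and $S_Z$. Hence the maximal distance $\eps$ from $S_Z$ of a slope along a unit vector of $S_Z$ is infinitesimal. If $\eps\ne0$, rescale a complement of $S_Z$ by $\eps$ and take standard parts as in Lemma~\ref{hull}. We obtain the product $\gen{S_Z}\times\fa/\gen{S_Z}$, in which no non-zero element of the first layer is central. By Theorem~\ref{KMX}, the shadows preserve the first factor. This contradicts the choice of $\eps$.

By induction on the dimension, we may now assume that $V_1=S_Z$. If $\dim Z=1$, then $\fa$ is a Heisenberg algebra. Otherwise
\[
[x,y]=\omega(x,y)Z_1+\omega(Jx,y)Z_2,
\]
where $\omega$ is symplectic and $J$ is $\omega$-self-adjoint without real eigenvalues. We show that Corollary~\ref{translation} applies, so that every line is invariant.

Let $X_i$ and $X^i$ be $\omega$-dual bases of the generalized eigenspace $V_\mu$ of $J$. The tensors $\sum X_i\otimes J^jX^i$ are antisymmetric. So in the enveloping algebra,
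\[
\textstyle\sum_iX_i\,(J^jX^i)=\frac12(\dim V_\mu)\,\mu^j\,(Z_1+\mu Z_2).
\]
The central components of a contact field satisfy $Xu_2=(JX)u_1$, and they determine the field. It follows that $(Z_1+\mu Z_2)(u_2-\mu u_1)=0$. So a field of polynomial growth is polynomial along the centre. By induction on that degree, $u$ solves an elliptic system on $V_1$ with constant coefficients and polynomial right-hand side, and is polynomial. Thus $A$ has Liouville type.

Let $V^+=\bigoplus_{{\rm Im}\,\mu>0}V_\mu$, which has even dimension. A graded automorphism maps $V^+$ to itself or to its conjugate, according to the sign of its determinant. By Theorem~\ref{KMX}, the first layer of a shadow, in suitable complex coordinates, is killed by $V^+$. Hence it is killed by $Z_1+\mu Z_2$. It grows sublinearly along the centre, so it does not depend on the centre. It is then a holomorphic Lipschitz function on $V_1$, and so it is affine.
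\end{proof}

\subsection{Blocks}

A \emph{block} of a system is a minimal non-zero subspace $S$ of a weight space such that $\gen S$ is invariant. By Lemma~\ref{young}, the lowest weight space contains a block.

Each block generates a Carnot system. Indeed, $w$ takes a single value $j$ on $S\setminus0$, by Lemma~\ref{compare}. So $S$ lifts to $\fg^j$ in the original group, and its coordinates lift to functionals vanishing on $\fg^{j+1}$. The self-maps of the original family are quasi-isometries with real constants. So up to tame errors, these coordinates change by at most $Cs$ along $e^{sY}$, $Y\in\fg^j$, with $C$ finite.

\begin{lemma}
\label{closure}
Let $\fI$ be the ideal generated by a block $S$. Either $\fI=\gen S$, or $\dim S=1$ and $D_0$ vanishes on $\fI$.
\end{lemma}

\begin{proof}
By Lemma~\ref{module}~(ii), $D_0(S,\cdot)$ lies in $S_0=\{Y\in S:[\fa,Y]\subseteq[\fI,\fI]\}$. So every subspace between $S_0$ and $S$ generates an invariant subalgebra. If $S_0=S$, then $\fI=S+[\fI,\fI]$, so $\fI=\gen S$. Otherwise $S_0=0$ and $\dim S=1$, and Lemma~\ref{module}~(ii) gives $D_0=0$.
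\end{proof}

\begin{proposition}
\label{blocks}
In every system, a block $S$ generates an abelian or a Heisenberg algebra. If $\dim S\ge2$, then $w=1$ on $S\setminus0$.
\end{proposition}

\begin{proof}
We first construct a preserved filtration $t^*$ of the original group. Apply Proposition~\ref{rankone} to $\gr_w\fg$, choose a block in the resulting subalgebra, divide by the ideal it generates, and repeat. When we reach finite type, apply Proposition~\ref{select}. This gives a flag of invariant ideals $0=\fI_0\subset\fI_1\subset\dotsb\subset\gr_w\fg$. By Lemma~\ref{closure}, each factor $\fI_k/\fI_{k-1}$ is of one of two kinds:
\begin{enumerate}
\item[(a)] it is abelian or Heisenberg, and generated by its first layer;
\item[(b)] it is abelian, and $D_0$ vanishes on it.
\end{enumerate}
Choose an adapted basis of $\fg$, and generic real numbers $1\gg\eta_1\gg\eps_1\gg\eta_2\gg\eps_2\gg\dotsb>0$. In case (a), give the basis vectors of the $k$-th factor the weights $t^*=(1+\eta_k)w$. In case (b), list them by increasing $w$, and give the $i$-th one the weight $t^*=w+\eta_k+i\eps_k$. This defines a filtration.

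Let $E$ be a basis vector in the $k$-th factor. In case (a), put $\fn=\fI_k$. In case (b), put $\fn=\fI_{k-1}+(\fI_k)_{<w(E)}+\Rz E$. Then $\fn$ is invariant, and all its basis vectors have ratio $t^*/w$ at least that of $E$. So the increment of a self-map along $\exp(R^{t^*(E)}E)$ has its $\fn$-coordinates in the $t^*$-box. The other coordinates lie there by Lemma~\ref{back}, as $\eta_1\ll\gamma$. Hence $t^*$ is preserved.

Now let $S$ be a block of weight $a$ in any system, with $\dim S\ge2$, and put $\fb=\gen S$. By Lemma~\ref{compare}, $t^*$ takes a single value $\sigma$ on $S\setminus0$. This weight is not simple, so it is of the form $1+\eta_k$, and $w=1$ on $S\setminus0$. The weights $2\sigma,3\sigma,\dotsc$ have total multiplicity at most one. So the elements $Y\in\fb_{ja}$ with $t^*(Y)>j\sigma$ span an invariant ideal $\fz$ of codimension at most one in $\fb^2$.

Since $S$ is a block, the deviations span $\fb^{\ab}$. By Lemma~\ref{module}~(i), $[\fb,\fz]=[\fz,\fz]\subseteq[\fb,[\fb,\fz]]$, so $\fz$ is central. For $z\in\exp\fz$, the increment $c(z,x)$ changes by $O(\eps^2)$ along a horizontal segment of length $\eps$. So it is independent of $x$ and additive in $z$, and it equals $z$ by \eqref{poly}. Thus all subspaces of $\fz$ are invariant.

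If $\dim\fb^2\ge2$, we may therefore pass to a quotient with $\dim\fb^2=2$. This has a non-zero element of rank at most one: take a null vector of a degenerate member of the complex pencil if $\dim V_2=2$, and an element commuting with $V_2$ otherwise. Proposition~\ref{rankone} then contradicts minimality of $S$. So $\dim\fb^2\le1$, and one more application of Proposition~\ref{rankone} finishes the proof.
\end{proof}

\begin{corollary}
\label{weights}
Let $\fk$ be the smallest real graded ideal containing all deviations of a system, and let $\fn\subseteq\fk$ be an invariant ideal. Every weight of $[\fk,\fn]$ has the form $2a$, where $a$ is the weight of a block of dimension at least two in a subquotient of $N$. For such $a$, we have $\fn_a\not\subseteq\fa^2$.
\end{corollary}

\begin{proof}
By Lemma~\ref{module}~(i), $[\fk,\fj]=[\fj,\fj]$ for all invariant ideals $\fj\subseteq\fk$. Suppose that the deviations along $N$ do not span $\fn^{\ab}$. By Lemma~\ref{module}~(iii), there is an invariant ideal $\fj$ of codimension one in $\fn$. Then $[\fk,\fn]=[\fn,\fn]=[\fn,\fj]\subseteq[\fk,\fj]$, and we use induction.

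So suppose that they span. Then $[\fn,\fj]=[\fj,\fj]$ for all invariant ideals $\fj$ of the system on $N$. Let $\fj_0=0$, and let $\fj_i/\fj_{i-1}$ be the ideal generated by a block $S_i$ in the lowest weight $a_i$ of $\fn/\fj_{i-1}$. Then $\fj_i/\fj_{i-1}=\gen{S_i}$, so the weights of $\fj_i$ are at most $2a_i$. Modulo $[\fn,\fj_{i-1}]$, the space $[\fn,\fj_i]=[\fj_i,\fj_i]$ is therefore spanned by brackets of two lifts of elements of $S_i$. This proves the first claim. The second follows from Proposition~\ref{blocks}, since $w\ge2$ on $\fa^2$.
\end{proof}

\section{Applications to rigidity I}
\label{s:I}

Our goal in this section is to show that the least rigid ideal has step at most two.

\subsection{Heisenberg ideals}

The following lemma adapts Gromov's use of Rumin's forms in the H\"older problem \cite{Gro,Rum}.

\begin{lemma}
\label{heis}
Suppose that a block $S$ of weight $a$ generates a Heisenberg algebra $\fn$ which is an ideal. Let $\fc$ be its centralizer. Then $\gen{\fc_{<2a}}$ is invariant.
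\end{lemma}

\begin{proof}
We have $A=NC$, and $A/C\cong S$. Let $Y\in\fc_b$ with $b<2a$. By Lemma~\ref{young}, it suffices to show that $c(e^Y,x)\in C$. Suppose not.

Let $x_j=xe^{j\eps Y}$ for $0\le j\le J=1/\eps$. Choose $c_j\in C$ of norm $O(\eps^{1/b})$ with $c(e^{\eps Y},x_j)\in c_jN$, and set
\[
F_j(n)=(\Psi(x)c_0\dotsm c_{j-1})^{-1}\Psi(x_jn)\qquad(n\in N).
\]
These are bi-Lipschitz maps of $N$ with a finite constant. As $Y$ commutes with $N$, consecutive ones are at uniform Carnot distance $d=O(\eps^{a/b})$. Note that $Jd^2\to0$ as $\eps\to0$.

The map $F_0$ and the non-zero $S$-component of $F_J(e)$ do not depend on $\eps$. Rescale at a much smaller scale, and then near a point of differentiability of the shadow. We may then assume that $F_0$ is as close as we like to a real automorphism on a fixed ball, while $F_J$ moves this ball infinitely far away.

Let $\dim S=2k$, let $\vartheta$ be the contact form, and let $\Sigma$ be a Legendrian $k$-sphere in the ball. Choose a real compactly supported $k$-form $\beta$ with $\int_{F_0\Sigma}\beta\ge1$. We have $\int_{F_J\Sigma}\beta=0$. Wedging with $d\vartheta$ maps $\Lambda^{k-1}S^*$ onto $\Lambda^{k+1}S^*$. So after adding a multiple of $\vartheta$ to $\beta$, we have $d\beta=\vartheta\wedge\beta'$.

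Join $F_j|_\Sigma$ to $F_{j+1}|_\Sigma$ by the homotopy $F_j\exp(\tau v)$, $0\le\tau\le1$. The vector $\partial_\tau$ has size $O(d)$, with $\vartheta(\partial_\tau)=O(d^2)$. Unit tangent vectors of $\Sigma$ have images of size $O(1)$, on which $\vartheta=O(d)$. By Stokes' theorem, consecutive integrals of $\beta$ differ by $O(d^2)$. Here we compute with piecewise linear interpolations on $\Sigma$, whose mesh tends to zero. Summing over $j$ and letting $\eps\to0$ gives a contradiction.
\end{proof}

\subsection{A heat equation}

For $\ell\in\fa^*$, we write $(X\ell)(v)=\ell([v,X])$.

\begin{proposition}
\label{heat}
Consider a system on $A$. Let $\ell\ne0$ be a functional of weight $m>2$ with $\ell(\fa^4)=0$. Suppose that $X\in\fa_1$ and $W\in\fa_2$ satisfy $X^2\ell=W\ell$. Then $X$ and $W$ lie in a proper invariant subalgebra.
\end{proposition}

\begin{proof}
Suppose not. Dividing by the largest invariant ideal in $\ker\ell$, we may assume that it is zero. Let $\fm=\gen{X,W}$. Evaluating $X^2\ell=W\ell$ on $X$, $W$ and $[X,W]$ gives $\ell(\fm)=0$. Let $\fk$ be as in Corollary~\ref{weights}. Since $\fm+\fk$ is invariant, $\fa=\fm+\fk$. After a left translation, each map has the form $\Psi(x)=x\exp v(x)$ with $v(x)\in\fk$.

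\emph{Step 1: The equation.} Let $\fn$ be the ideal generated by $\fk_{<m/2}$. It is invariant. By Corollary~\ref{weights}, all weights of $[\fk,\fn]$ are less than $m$. So $\ell$ vanishes on the ideal $\fj=[\fk,\fn]+\fa_{>m}$, and $[\fk,\fk]\subseteq\fj+\fa_m$. Let $s$ be the component of weight $m/2$ of $v$ modulo $\fn$.

Let $Y$ be homogeneous, and let $\lambda$ be a homogeneous functional of larger weight which vanishes on $\fj$. Then $\lambda D(e^{\eps Y},x)=O(\eps^{1+\gamma})$. Expanding with the Campbell--Hausdorff formula and summing, we obtain
\begin{equation}
\label{line}
d\lambda(v)=(Y\lambda)(v)\,dy+\tfrac12\lambda[s,ds]\qquad\text{along }xe^{yY}.
\end{equation}
The last term is a limit of Riemann sums, and it is absent unless $\lambda$ has weight $m$.

Since $m/2>1$, \eqref{line} shows that $s$ is constant along $X$. By Lemma~\ref{mautner}, it is invariant under the ideal generated by $X$. Put $u=\ell(v)$ and $p=(X\ell)(v)$. Then $Xu=p$ and $Xp=(W\ell)(v)$.

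Let $\tilde M$ be the free nilpotent group on $X,W$, of the same step as $A$, and $\tilde M_0$ the normal closure of $X$. For $g_0\in\tilde M_0$, the function $\tilde u(g)=u(xg_0g)-u(xg)$ on $\tilde M$ satisfies
\[
X^2\tilde u=W\tilde u,
\]
because the two terms $\ell[s,ds]$ cancel. The operator $X^2-W$ is homogeneous, and hypoelliptic by H\"ormander's theorem. Its interior estimates on large balls \cite{Fol} show that $\tilde u$, which has polynomial growth, is a polynomial of bounded degree. The field $X$ is a combination, with polynomial coefficients, of right invariant fields of $\tilde M_0$. Mollifying on the left, we conclude that $p=Xu$ is polynomial on each coset of $M$.

By \eqref{poly}, $X\ell$ kills all deviations along $M$. By the cocycle identity, so does the module $\cP=U(\fm)X\ell$, which contains $W\ell$. Let $\fk'=\fk\cap\cP^\perp$. This is an ideal containing $[\fk,\fk]$, and $\ell[\fm,\fk']=0$.

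\emph{Step 2: Deviations along $K$.} We claim the following. Let $\lambda$ be a homogeneous functional which kills $[\fk,\fk]$ and all deviations along $M$. Let $Y\in\fk$ be homogeneous of smaller weight. Then $U(\fm)\lambda$ kills all deviations along $Y$.

By Lemmas~\ref{young} and \ref{mautner}, $\lambda(v)$ is invariant under the normal closure $K_Y$ of $Y$ in $K$. For $g\in M$, we have $\lambda(v(xg))=\lambda(\Ad(g^{-1})v(x))$, and this function of $x$ is invariant under $gK_Yg^{-1}$. For a dense set of tuples $(g_1,\dotsc,g_n)$, the functionals $\lambda\Ad(g_i^{-1})$ span $U(\fm)\lambda$. Then the product of the difference operators along the $\Ad(g_i)Y$ kills $\mu(v)$, for all $\mu\in U(\fm)\lambda$. Letting $g_i\to e$, we see that $\mu(v)$ is polynomial along $Y$. Now \eqref{poly} proves the claim.

Take $\lambda=X\ell$. As $m/2<m-1$, the deviations along $\fk_{\le m/2}$ lie in $\fk'$. So $\gen{\fk'_{<m/2}}$ is invariant. It is contained in the ideal $\fk'\cap\fn\cap\ker\ell$, so it is zero. It follows that $\gen{\fk'_{m/2}}$ is invariant.

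\emph{Step 3: The case $\fk'_{m/2}\ne0$.} Take a block $S\subseteq\fk'_{m/2}$, and let $\fI$ be the ideal it generates. We have $\ell[\fm,\fI]=0$ and $[\fk,\fI]=[\fI,\fI]$. So $\ell(\fI)=\ell[S,S]$, and this is non-zero. By Proposition~\ref{blocks} and Lemma~\ref{closure}, $\fI=\gen S$ is a Heisenberg algebra. It commutes with $X$ and $W$, because $\ell[\fm,S]=0$. Lemma~\ref{heis} now gives a proper invariant subalgebra containing $X$ and $W$.

\emph{Step 4: The case $\fk'_{m/2}=0$.} The deviations along $\fk_{m/2}$ now have weights greater than $m/2$. So all blocks of weight $m/2$ in subquotients of $K$ are lines, and $\ell[\fk,\fk]=0$ by Corollary~\ref{weights}. By \eqref{line}, $u$ itself solves the heat equation. So it is polynomial on cosets of $M$, and $\ell$ kills the deviations along $M$.

Let $\fI=\fk'\cap\ker\ell$, which is an ideal. By Step 2 with $\lambda=\ell$, the deviations along $X$, $W$ and $\fI_{\le2}$ all lie in $\fI$. By Lemma~\ref{young}, $\gen{X,W,\fI_{\le2}}$ is invariant. It lies in $\ker\ell$, so it is proper.
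\end{proof}

\subsection{Rigidity modulo an ideal of step two}

\begin{proposition}
\label{proper}
For a family on a group of step at least three, there is a proper matched ideal $\fn$ with $[\fg,[\fg,\fn]]\ne0$.
\end{proposition}

\begin{proof}
Choose $\ell$ with $\ell(\fg^4)=0\ne\ell(\fg^3)$. There is $X_0$ with $X_0^2\ell\ne0$. Otherwise $\ell[[\cdot,\cdot],\cdot]$ would be alternating, and zero by the Jacobi identity. If $X_0^2\ell=W\ell$ for some $W$, put $X=X_0$. If not, then by duality there is $W$ with $W\ell=0$ and $(X_0^2\ell)(W)\ne0$, and we put $X=0$. In both cases $X^2\ell=W\ell$, and $X$ or $W$ lies outside the second centre.

By Lemma~\ref{filt}, there is a minimal admissible filtration $t$ with $X\in\fg_{\ge1}$ and $W\in\fg_{\ge2}$. Suppose that it is positive. Then $m=\max\{a:\ell(\fg_{\ge a})\ne0\}>2$. The relation $X^2\ell=W\ell$ passes to the classes of $X$, $W$ and $\ell$ in weights $1$, $2$ and $m$. By Proposition~\ref{heat} and Lemma~\ref{mautner}, the classes of $X$ and $W$ lie in a proper invariant ideal. Corollary~\ref{shrink} then contradicts minimality. So $\fn=\fg_{>0}$ is proper. It is matched and contains $X$ and $W$.
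\end{proof}

\begin{theorem}
\label{steptwo}
The least rigid ideal $\fk$ of any family has step at most two.
\end{theorem}

\begin{proof}
We use induction on $\dim G$. First we show that every matched ideal $\fn\subseteq\fk$ with $\fn\ne\fg$ has step at most two. Let $\fn$ be a minimal counterexample. By induction, the least rigid ideal of the restricted family is proper. It is $G$-stable, since we may change base points. So it lies in an ideal $\fj$ of $\fg$ which has codimension one in $\fn$.

On the orbit through $x$, the map $f$ is close modulo $J$ to a tame character $\pi_x:\fn'\to\fn/\fj$. Any two orbits are at bounded distance, so $\pi_x=\pi_e\Ad(x)$. By (P3), $\pi_x=\pi_e$. Hence $\fj$ is matched. By Lemma~\ref{average}, $[\fn,\fn]=[\fn,\fj]=[\fj,\fj]$, and so $\fj^3=\fn^3\ne0$. This contradicts minimality.

It remains to exclude the case that $\fk=\fg$ has step at least three. Take $\fn$ from Proposition~\ref{proper}. Lemma~\ref{average} gives $[\fg,\fn]=[\fn,\fn]$. So $\fn^3=[\fg,[\fg,\fn]]\ne0$, which we have just ruled out.
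\end{proof}

\section{Applications to rigidity II}
\label{s:II}

We return to the original groups $G$ and $H$. They have isomorphic Carnot groups by \cite{Pan}.

\subsection{Averaging the Maurer--Cartan form}

Choose an ergodic invariant probability measure on $\Omega$, and a point $f$ which is generic for averages over balls \cite{Tem}. View $f$ as an $R$-model. Let $\fk$ be the least rigid ideal, with homomorphism $\pi$, and put
\[
\fc=[\fk,\fk],\qquad\fn=\fk\cap\fg^2,\qquad\fk'=\ker\pi,\qquad\fn'=\fk'\cap\fh^2.
\]
By Theorem~\ref{steptwo}, $\fc$ is central in $\fk$. So $\fh$ acts on $\fk/\fc$ and on $\fc$ through $\pi$.

Multiply $f$ on the right by a polynomial lift of $f(x)^{-1}\pi(x)\in G/K$. Then $f\equiv\pi$ modulo $K$, and $\theta=f^{-1}df:H\to\Hom(\fh,\fg)$ is tame, as are its derivatives. By (P1), we may decrease $R$ so that the non-zero singular values of the differential $\Hom(\fh,\fc)\to\Hom(\Lambda^2\fh,\fc)$ have tame inverses. Tame coboundaries then have tame primitives.

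For linear maps $\phi$, $y$, $y'$, set
\[
\Delta(\phi)(X,Y)=[\phi X,\phi Y]-\phi[X,Y],\qquad Q(y,y')(X,Y)=[yX,y'Y]+[y'X,yY].
\]
The Maurer--Cartan equation reads $X\theta(Y)-Y\theta(X)+\Delta(\theta)(X,Y)=0$.

A \emph{mean} $\mathbb E$ is an average with weight $(R^\tau-d(x,\cdot))_+$, where $x$ is moderate and $\tau>0$ is real. Let $k$ be the residue field of $O$, an ordered field containing $\Rz$. Let $\cD\subseteq\Hom(\fh,\fk/\fc)\otimes k$ be the span of the differences of means of $\theta$, and $\cQ$ the span of $Q(\cD,\cD)$.

The next lemma is a form of compensated compactness. It is a quantitative version of the vanishing of reduced cohomology used in \cite{Sha,Sau}.

\begin{lemma}
\label{divcurl}
For every mean, there are a right convolution operator $S$ and a tame $\sigma:\fh\to\fc$ such that $\phi=\mathbb E\theta+\sigma$ and $y=S\theta-\mathbb E\theta$ satisfy
\[
\Delta(\phi)=-\tfrac12\,\mathbb E\,Q(y,y)\qquad\text{over }k.
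\]
The kernel of $S$ has mass one and finite total variation, and unit right translations change it by a small amount. In particular, each $S\theta(x)$ is, up to a small error, an integral of means of $\theta$. So $y$ takes values in $\cD$, and $\Delta(\phi)\in\cQ$.
\end{lemma}

\begin{proof}
Let $\psi_0=\theta-\mathbb E\theta$. Averaging the Maurer--Cartan equation gives $\Delta(\mathbb E\theta)=-\frac12\mathbb EQ(\psi_0,\psi_0)$, up to $R^{-\tau/2}$. So $\psi_0$ is closed up to the same error, as a form with coefficients in the module $\fk/\fc$.

Choose a basis $Y_1,\dotsc,Y_n$ of $\fh$ with $[\fh,Y_i]\subseteq{\rm span}(Y_j:j<i)$, and real numbers $\tau=\tau_0\gg\tau_1\gg\dotsb\gg\tau_n>0$. Fix a smooth compactly supported function on $\Rz$ with integral one, whose next $q-1$ moments vanish, for a large $q$. Let $S_i$ be convolution with it along $Y_i$, at scale $R^{\tau_i}$. Put $\psi_i=S_i\psi_{i-1}$ and $S=S_n\dotsm S_1$. The statements about the kernel follow from the order of the scales.

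By induction, $\psi_{i-1}$ has tame derivatives, while $d\psi_{i-1}$ and $Y_j\psi_{i-1}$ for $j<i$ are $O(R^{-\tau_{i-1}/2})$, together with their derivatives. These errors stay small after multiplication by any fixed power of $R^{\tau_i}$, and we ignore them. Then $Y_i$ commutes with $d$.

Cartan's formula gives $d\iota+\iota d=Y_i+\nu$, where $\iota$ is contraction with $Y_i$ and $\nu$ is a constant matrix with $\nu^q=0$. So $Y_i^q=(Y_i+\nu)P$ for a polynomial $P$ in $Y_i$ and $\nu$. Moreover $1-S_i=Y_i^qS_i'$ for a convolution $S_i'$ of norm $O(R^{q\tau_i})$. Hence $\psi_{i-1}-\psi_i=d\alpha$ with $\alpha=\iota PS_i'\psi_{i-1}$, and
\[
Q(\psi_{i-1},\psi_{i-1})-Q(\psi_i,\psi_i)=d[\alpha,\psi_{i-1}+\psi_i].
\]
Up to a small error, the mean of the right-hand side is the coboundary of a constant map $\fh\to\fc$. Sum over $i$ and choose a tame primitive.
\end{proof}

\begin{lemma}
\label{leaf}
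Every $y\in\cD$ satisfies $[y\fk',\fn]\subseteq\fg''$ and $[y\fn',\fk]\subseteq\fg''$.
\end{lemma}

\begin{proof}
Consider the ideals $\fz_1=\{v\in\fk:[v,\fn]\subseteq\fg''\}$ and $\fz_2=\{v\in\fk:[v,\fk]\subseteq\fg''\}$. Take the graded system of the lower central filtration of $\fk$, for the restricted family. By Lemmas~\ref{young}, \ref{mautner} and \ref{compare}, the subalgebra and the ideal generated by $\fn/\fc$ are invariant. By Lemma~\ref{module}~(i), all first layer deviations lie in $\fz_1/\fc$. By Lemma~\ref{module}~(ii), those along $\gen{\fn/\fc}$ lie in $\fz_2/\fc$.

For a unit vector $Y\in\fk'$, let $\chi(Y,x,s)$ be the class of $s^{-1}\log c_f(e^{sY},x)$ modulo $\fz_1$. The increments of $f$ along $e^{sY}$ at two points of a $K'$-orbit are related by a self-map. So by (P1) and (P2),
\[
|\chi(Y,x,s)-\chi(Y,xg,s)|\le s^{-\gamma}
\]
whenever $s$ is moderate but not tame and $g$ has length at most $s$ in $K'$. Summing over dyadic scales, $\chi(Y,x,s)$ is within $O(s^{-\gamma})$ of a limit $\chi(Y,x)$ which is constant on the orbit. This limit is the average of $\theta(Y)$ over the orbit, so it is tame and linear in $Y$.

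Any two orbits are at bounded distance, so $\chi(Y,x)=\pi(x)^{-1}\chi(\Ad(x)Y,e)$. By (P3), $\chi$ does not depend on $x$. Therefore all means of $\theta(Y)$ agree over $k$ modulo $\fz_1$.

If $Y\in\fn'$, then $e^{sY}$ has length $O(\sqrt s)$ in $H$. By Lemma~\ref{young}, the rescaled increments along it lie in $\exp\gen{\fn/\fc}$. So the same argument works modulo $\fz_2$.
\end{proof}

\subsection{From averages to isomorphisms}

\begin{theorem}
\label{main}
If $G$ and $H$ are quasi-isometric, then $\fg/\fg''\cong\fh/\fh''$.
\end{theorem}

\begin{proof}
We work over $k$. The words ``filtered'' and ``graded'' refer to the lower central series, and $y_1$ is the map induced by $y$ on abelianizations. Let $\phi_0$ be the map given by Lemma~\ref{divcurl} for a mean $\mathbb E$ centred at $e$, and $y=y(x)$ the corresponding function.

\emph{Step 1: The first layer.} The component $\theta_1$ differs from that of the unmodified map by the derivative of a tame function. So $y_1$ is finite, and the same holds for every other mean. Up to a small error, $S$ is unchanged if we first average over a ball of real radius. As $f$ is generic, the mean ergodic theorem shows that
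\begin{equation}
\label{ergodic}
\mathbb E|y_1|\ \text{ is infinitesimal.}
\end{equation}
For the same reason, the first layer of $f$ on $B(e,r)$ is within $o(r)$ of a linear map, namely the standard part of $(\phi_0)_1$. This map is onto, since $f$ is a quasi-isometry.

The elements of $\cD$ are cocycles. So they lift to filtered maps into $\fk$ whose graded parts are bounded by their first layers. Hence $Q(y,y')$ is filtered, with graded part $O(|y_1||y'_1|)$. By induction on the layers, every $\phi$ from Lemma~\ref{divcurl} is filtered, with finite graded part. By \eqref{ergodic}, the standard part of $\gr\phi_0$ is a surjective homomorphism, hence an isomorphism. So $\phi_0$ is bijective.

\emph{Step 2: Passing to the quotient.} The forms in $\cQ$ map $\fh^2\times\fh^2$ into $\fg''$. So every $\phi$ maps $\fh''$ into $\fg''$. In particular $\dim\fh''\le\dim\fg''$, and equality holds by symmetry.

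From now on, we replace $\fg$ and $\fh$ by their metabelian quotients, and $\fk$ and $\fn$ by their images. Thus $\fn$ is abelian. We identify the two vector spaces by $\phi_0$, which takes $\fk'$ to $\fk$ and $\fn'$ to $\fn$. The bracket of $\fh$ becomes $[\cdot,\cdot]-\Delta_0$, where
\[
\Delta_0=-\tfrac12\,\mathbb E\,Q(y,y)\in\cQ.
\]

For an endomorphism $z$, put $\partial z(X,Y)=[zX,Y]+[X,zY]-z[X,Y]$. Every $\phi$ from Lemma~\ref{divcurl} has the form $1+z$ with $z:\fg\to\fk$, and
\begin{equation}
\label{relation}
\partial z+z\Delta_0=\Delta(\phi)-\tfrac12Q(z,z)-\Delta_0\in\cQ.
\end{equation}
Let $\fc_1=[\fk,\fn]$. Modulo $\fc_1$, the form $Q$ depends only on first layers. So $\Delta_0$ and \eqref{relation} are finite modulo $\fc_1$.

By Lemma~\ref{leaf}, $[z\fk,\fn]=[z\fn,\fk]=0$. So $\cQ$ vanishes on $\fn\times\fg$, and by \eqref{relation}, so does $\partial z$. Evaluating $\partial z$ on $\fn\times\fk$ gives $z\fc_1=0$. Thus $z\in\cE\otimes k$, where $\cE$ is the real vector space
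\[
\cE=\{z:\fg\to\fk\ \text{filtered}\ :\ [z\fn,\fk]=0,\ z\fc_1=0,\ \partial z(\fn,\fg)=0\}.
\]
Modulo $\fc$, each $y(x)$ is an integral of such maps $z$, with finite total variation. We replace $y(x)$ by that integral, which does not change $Q(y,y)$. Then $y(x)\in\cE\otimes k$, its graded part is finite, and $\partial y+y\Delta_0$ is finite modulo $\fc_1$.

\emph{Step 3: Absorbing the large part.} Choose a real linear section of $z\mapsto z_1$ on $\cE$, and let $s(x)$ be its value at $y_1(x)$. Then $|s|=O(|y_1|)$, and $a=y-s$ takes values in $\fn$. We have no finite bound on $a$. Expanding the definitions gives
\[
\partial s(aX,Y)+\partial s(X,aY)+s\,\partial a(X,Y)=\partial(sa)(X,Y)+Q(s,a)(X,Y).
\]
The first two terms vanish, as $s\in\cE\otimes k$. Also $Q(a,a)=0$. Putting $b=\mathbb E(sa)$, we get
\[
\Delta_0=-\tfrac12\,\mathbb EQ(s,s)+\partial b-\mathbb E(s\,\partial a).
\]

The map $b$ is filtered and takes values in $\fn$. Its graded part is infinitesimal by \eqref{ergodic}. So $u=1-b$ is invertible. Since $\fn$ is abelian, $[uX,uY]=u[X,Y]-\partial b(X,Y)$. Hence the defect of $u$, as a map from $\fh$ to $\fg$, is
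\[
\Delta(u)=\Delta_0-b\Delta_0-\partial b=-\tfrac12\,\mathbb EQ(s,s)-\mathbb E\big(s(\partial a+a\Delta_0)\big).
\]
The form $\partial a+a\Delta_0=(\partial y+y\Delta_0)-\partial s-s\Delta_0$ is finite modulo $\fc_1$, and $s$ kills $\fc_1$. So $\Delta(u)$ is infinitesimal by \eqref{ergodic}. Moreover, $\Delta(u)$ vanishes on $\fn\times\fg$, while $u^{-1}-1$ takes values in $\fn$. Therefore $u$ transports the bracket of $\fh$ to
\[
[\cdot,\cdot]-\Delta(u)(u^{-1}\cdot,u^{-1}\cdot)=[\cdot,\cdot]-\Delta(u),
\]
which is infinitely close to the bracket of $\fg$.

\emph{Step 4: Conclusion.} Choose real splittings of the two filtrations, and write $u\phi_0=\beta\upsilon$. Here $\beta$ is graded, and $\upsilon$ lies in the unipotent group of filtered linear automorphisms of $\fh$ with trivial graded part. The map $\beta$ is finite, with invertible standard part $\beta_0$. By Step 3, the pullback of the bracket of $\fg$ under $\beta_0$ lies in the closure of the orbit of the bracket of $\fh$ under this real unipotent group. Orbits of unipotent groups in linear representations are closed \cite{Ros}. So the two Lie algebras are isomorphic.
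\end{proof}

\subsection{Consequences}

\begin{corollary}
\label{metab}
If $G$ is metabelian and $H$ is quasi-isometric to $G$, then $H\cong G$.
\end{corollary}

\begin{proof}
By Theorem~\ref{main}, $H/H''\cong G$. As $\dim H=\dim G$, the subgroup $H''$ is trivial.
\end{proof}

\begin{corollary}
Let $\Gamma$ and $\Lambda$ be finitely generated torsion-free nilpotent groups, with $\Gamma$ metabelian. They are quasi-isometric if and only if their real Malcev completions are isomorphic. In that case, $\Lambda$ is metabelian.
\end{corollary}

\begin{proof}
Each group is quasi-isometric to its real Malcev completion and has the same derived length. Now apply Corollary~\ref{metab}.
\end{proof}

We divided by $\fg''$ for two reasons: to turn the inclusions in Lemma~\ref{leaf} into commutation relations, and to have $Q(a,a)=0$. Theorem~\ref{steptwo} and Lemma~\ref{divcurl} hold in every derived length.

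\end{document}
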